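\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\providecommand\ufootnote[1]{{\let\thefootnote\relax\footnote[0]{#1}}}
\newcommand{\cb}{\mathbb C}
\newcommand{\pb}{\mathbb P}
\newcommand{\hb}{\mathbb H}
\newcommand{\ac}{\mathcal A}
\newcommand{\bc}{\mathcal B}
\newcommand{\fc}{\mathcal F}
\newcommand{\hc}{\mathcal H}
\newcommand{\kc}{\mathcal K}
\newcommand{\oc}{\mathcal O}
\newcommand{\ci}{{\mathcal C}^\infty}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{On the Levi problem in compact complex surfaces}
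\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\ufootnote{\hskip-0.6cm {\it A.M.S. Classification}~: 32E40, 32F10, 32J15, 32U40.\newline
{\it Key words}~: Levi problem, Compact complex surface, Positive current, Duality.}

\section{Introduction}

Let $X$ be a connected compact complex surface and $D\neq X$ a locally Stein open subset of $X$. The Levi problem asks when $D$ is Stein, or at least $1$-convex, that is, a proper modification of a Stein space at finitely many points. Every such $D$ is Stein when $X=\pb^2$ (Fujita \cite{Fu}, Takeuchi \cite{Ta}), whereas Grauert found examples in complex tori on which all holomorphic functions are constant (see the survey \cite{Siu2}). For open sets with arbitrary boundary, the classical methods need some special geometry: positive curvature or a strictly plurisubharmonic function (Elencwajg \cite{El}), or holomorphic vector fields (Hirschowitz \cite{Hi}, and \cite{IMS} for recent results on Hirzebruch and Hopf surfaces). On a general surface, the available theorems concern special boundaries. Diederich and Ohsawa \cite{DO} treated connected real analytic boundaries with a strictly pseudoconvex point. For smooth boundaries, Sibony \cite{Sib} located the obstruction in a positive $dd^c$-closed current. Canales Gonz\'alez \cite{Ca} and Deroin, Dupont and Kleptsyn \cite{DDK} proved $1$-convexity for the complements of certain foliated sets without transverse invariant measure.

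Here we treat all compact complex surfaces, K\"ahler or not, and we assume nothing about the boundary. Our main result says that \emph{$D$ is $1$-convex unless $\pa D$ contains the support of a nonzero closed positive $(1,1)$-current whose self-intersection number is $\leq 0$} (see Theorem \ref{main}). So every counterexample has on its boundary an object of one of the two classical kinds: a negative curve, or a closed current of square zero as in Grauert's example.

Section 2 deals with the intersection form on positive $dd^c$-closed currents. From Buchdahl's Nakai--Moishezon criterion we obtain strictly positive representatives whose Lelong numbers vanish uniformly. In section 3 these are turned into exhaustion functions. This is enough when $\pa D$ contains no negative curve and carries a current of positive square.

Section 4 handles currents of square zero which are not closed. If $\pa D$ carries no closed positive current, we show that the hull of a compact subset of $D$ can be separated from $\pa D$ by a function of finite Dirichlet energy. With this function we perturb the current, away from the hull, so that its square becomes positive.

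The main theorem and its applications are in section 5. On a fake projective plane, and on certain quotients of the bidisc, \emph{every} locally Stein proper open subset is Stein (see Corollary \ref{fake}). These surfaces are of general type and have no holomorphic vector fields. We also prove $1$-convexity for the complement of an invariant set of a holomorphic foliation, with arbitrary singularities, when this set carries no directed closed current (see Corollary \ref{fol}).

\section{Pluriharmonic currents}

We normalize $d^c$ so that $dd^c=\frac{i}{\pi}\pa\ol\pa$. Forms and currents are real unless they are said to be holomorphic. By \cite{Ga} we may fix a hermitian form $\omega>0$ on $X$ with $dd^c\omega=0$ and $\int_X\omega^2=1$. The norm of $(1,1)$-forms is scaled so that
\begin{equation}\label{prim}
\alpha\wedge\alpha=-|\alpha|^2\omega^2\qquad\text{whenever }\alpha\wedge\omega=0 .
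\end{equation}
We write $W^k$ for the $L^2$ Sobolev spaces. A \emph{curve} is always compact and irreducible, and it is \emph{negative} if its self-intersection number is negative.

\begin{defin}
A \emph{pluriharmonic current} is a positive $(1,1)$-current $T$ on $X$ with $dd^cT=0$. A $(1,1)$-current $R$ with measure coefficients is \emph{diffuse} if its total variation $|R|$ satisfies
$$\lim_{r\to0}\ \sup_{x\in X}\ r^{-2}|R|(B(x,r))=0 .$$
\end{defin}

By the Cauchy--Schwarz inequality, forms with $L^2$ coefficients are diffuse. If $T$ is pluriharmonic, Skoda \cite{Sk} proved that $r^{-2}\int_{B(x,r)}T\wedge dd^c|z|^2$ is nondecreasing in $r$ in any chart. Hence
\begin{equation}\label{skoda}
|T|(B(x,r))\leq Cr^2\int_XT\wedge\omega ,
\end{equation}
where $C$ depends only on $(X,\omega)$.

The first part of the next lemma is the duality argument of \cite{Su} and \cite{Sib}.

\begin{lem}\label{hb}
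Let $L\subset X$ be compact. In each of the following cases there is $\lambda\in\ci(X)$ with $dd^c\lambda\geq\omega$ near $L$.

(i) No nonzero pluriharmonic current is supported in $L$.

(ii) $L$ lies in a finite union of curves and contains none of them.
\end{lem}

\begin{proof}
(i) The continuous $(1,1)$-forms which are strictly positive on $L$ form an open convex cone. If it misses $dd^c\ci(X)$, the Hahn--Banach theorem gives a nonzero functional which is nonnegative on the cone and vanishes on this subspace. That is a pluriharmonic current supported in $L$.

(ii) Remove from each curve a point which is not in $L$. What remains of the union is Stein, so it has a Stein neighborhood by \cite{Siu1}. Cut off a strictly plurisubharmonic function on this neighborhood.
\end{proof}

The operators $f\mapsto dd^cf\wedge\omega$ and $f\mapsto dd^c(f\omega)$ are elliptic, adjoint to each other, and have no term of order zero. Their kernels are therefore the constants, and both are invertible between distributions of mean zero. The inverses gain two derivatives and are bounded from measures to $L^1$.

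Let $\hc$ be the Hilbert space of $dd^c$-closed $(1,1)$-forms with $L^2$ coefficients, and set $\alpha\cdot\beta=\int_X\alpha\wedge\beta$. For a $(1,1)$-form $\alpha$ in $L^2$ we put
\begin{equation}\label{proj}
\Pi\alpha=\alpha-f\omega,\qquad\text{where}\quad dd^c(f\omega)=dd^c\alpha,\quad\int_Xf\omega^2=0 .
\end{equation}
Then $\Pi$ is a bounded projection onto $\hc$ which preserves smoothness. In particular smooth forms are dense in $\hc$.

Every $\alpha\in\hc$ can be written $\alpha=c\,\omega+\alpha_0+dd^cf$ with $c=\alpha\cdot\omega$, $\alpha_0\wedge\omega=0$ and $f\in W^2$. The last term has product zero with all of $\hc$, so $\alpha\cdot\alpha=c^2-\|\alpha_0\|^2$. The Cauchy--Schwarz inequality now gives the index theorem (compare \cite{Bu1}): for $\alpha,\gamma\in\hc$,
\begin{equation}\label{index}
\alpha\cdot\alpha>0,\quad\alpha\cdot\gamma=0,\quad\gamma\cdot\gamma\geq0\quad\Longrightarrow\quad\gamma\in dd^cW^2 ,
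\end{equation}
and in that case $\gamma\cdot\omega=0$.

Let $\bc\subset\hc$ be the space of smooth closed $(1,1)$-forms $\beta$ for which $\beta\wedge\omega/\omega^2$ is constant. It is finite dimensional, since its elements with $\beta\wedge\omega=0$ are anti-self-dual, hence harmonic. By the Poincar\'e--Lelong formula, each curve $E$ satisfies
$$[E]=\beta_E+dd^c\sigma_E ,$$
where $\beta_E\in\bc$, and $\sigma_E$ is smooth off $E$ and tends to $-\infty$ on $E$. If $\beta\in\bc$ and $\beta\cdot\omega=\beta\cdot\beta=0$, then $\beta=0$. So the norm of $\beta\in\bc$ is controlled by its products with finitely many fixed smooth forms $\alpha\in\hc$. Since $\beta_E\cdot\alpha=\int_E\alpha$, there is a constant $C$, independent of $E$, with
\begin{equation}\label{curves}
\|\beta_E\|\leq C\,\omega\cdot\beta_E .
\end{equation}

We denote by $\kc$ the set of $\alpha\in\hc$ such that
$$\alpha\cdot\alpha>0,\qquad\alpha\cdot\omega>0,\qquad\inf_E\frac{\alpha\cdot\beta_E}{\omega\cdot\beta_E}>0 .$$
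The infimum is over the negative curves, and is $+\infty$ if there are none. By \eqref{curves}, $\kc$ is an open neighborhood of $\omega$ in $\hc$. We will use the following theorem of Buchdahl (\cite{Bu1} for even first Betti number, \cite{Bu2} in general).

\begin{thm}\label{buch}
Let $\alpha$ be a smooth $dd^c$-closed $(1,1)$-form on $X$ with $\alpha\cdot\alpha>0$, $\alpha\cdot\omega>0$ and $\int_E\alpha>0$ for every negative curve $E$. Then $\alpha+dd^cg>0$ for some $g\in\ci(X)$.
\end{thm}

For forms which are only square integrable we have a substitute.

\begin{prop}\label{diffuse}
If $\alpha\in\kc$, there are $\eps>0$ and $g\in L^1(X)$ such that $S=\alpha+dd^cg$ is diffuse and $S\geq\eps\omega$.
\end{prop}

\begin{proof}
Choose $\eps,b>0$ such that the ball of radius $b$ around $\alpha'=\alpha-\eps\omega$ lies in $\kc$. For $k\geq0$ take a smooth $\gamma_k\in\hc$ with $\|\gamma_k-\alpha'\|<2^{-k-2}b$. For $k\geq1$ put
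$$\alpha_k=(2^k-1)\gamma_k-(2^k-2)\gamma_{k-1}.$$
Then $\|\alpha_k-\alpha'\|<b$, and $\sum_{k=1}^n2^{-k}\alpha_k=(1-2^{-n})\gamma_n$ tends to $\alpha'$.

Theorem \ref{buch} gives smooth functions $g_k$ of mean zero with $S_k=\alpha_k+dd^cg_k>0$. The masses $\int S_k\wedge\omega=\alpha_k\cdot\omega$ are bounded. Hence $dd^cg_k\wedge\omega$ is bounded in $L^1$, and so is $g_k$. With $g=\sum2^{-k}g_k$ we get $S=\eps\omega+\sum2^{-k}S_k$. By \eqref{skoda}, the terms with $k>n$ give mass at most $C2^{-n}r^2$ to any ball of radius $r$. The remaining terms are smooth and give mass $O(r^4)$. Since $n$ is arbitrary, $S$ is diffuse.
\end{proof}

\begin{prop}\label{class}
Every pluriharmonic current can be written $T=\rho_T+dd^cu$, where $u\in L^1(X)$ and $\rho_T\in\hc$ depends linearly on $T$. If $\supp T$ contains no negative curve, then $\rho_T\cdot\beta_E\geq0$ for all negative curves $E$, and $\rho_T\cdot\rho_T\geq0$.
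\end{prop}

\begin{proof}
Let $c=\int T\wedge\omega$ and choose $u\in L^1$ such that the current $\rho=T-dd^cu$ satisfies $\rho\wedge\omega=c\,\omega^2$. By \eqref{proj}, $\langle\rho,\alpha\rangle=\langle T,\Pi\alpha\rangle$ for every smooth $\alpha$. By Theorem \ref{buch}, $T$ is nonnegative on the smooth elements of $\kc$. Let $b>0$ be the radius of a closed ball around $\omega$ contained in $\kc$. For smooth $\gamma\in\hc$ of norm one we have $\langle T,\omega\pm b\gamma\rangle\geq0$, that is, $|\langle T,\gamma\rangle|\leq c/b$. Therefore $\rho$ has $L^2$ coefficients. By density, $\rho\cdot\alpha\geq0$ for all $\alpha\in\kc$.

Assume that $\supp T$ contains no negative curve, and let $E$ be one. By Lemma \ref{hb} there is a smooth $\lambda$ such that $\beta=\beta_E+dd^c\lambda\geq0$ near $E\cap\supp T$. Put $\sigma=\sigma_E-\lambda$. Let $\chi$ be a smooth convex function, constant near $-\infty$, with $\chi'=1$ on $[-N,+\infty)$. Then $\chi(\sigma)$ is smooth on $X$ and
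$$\beta+dd^c\chi(\sigma)\geq(1-\chi'(\sigma))\beta .$$
For large $N$ the right side is nonnegative on $\supp T$. Hence $\rho\cdot\beta_E=\langle T,\beta\rangle\geq0$.

If $\rho\cdot\rho<0$, the polynomial $q(t)=(\rho+t\omega)\cdot(\rho+t\omega)$ has a unique positive root $t_0$. For $t>t_0$ we have $\rho+t\omega\in\kc$, so $\rho\cdot(\rho+t_0\omega)\geq0$. This gives $q(t_0)\geq t_0\,\omega\cdot(\rho+t_0\omega)>0$, a contradiction.
\end{proof}

On K\"ahler manifolds, the square integrability of $\rho_T$ and the index theorem for pluriharmonic currents are due to Forn\ae ss and Sibony \cite{FS}. If $T$ is closed, then $\rho_T$ is a closed $L^2$ form in the de Rham class $\{T\}$, and $\rho_T\cdot\rho_T=\{T\}^2$.

\begin{lem}\label{walls}
Let $\alpha\in\hc$ satisfy $\alpha\cdot\alpha>0$, $\alpha\cdot\omega>0$ and $\alpha\cdot\beta_E\geq0$ for all negative curves $E$. Then equality holds for only finitely many of them, say $E_1,\dots,E_k$, and $\alpha-\sum a_i\beta_{E_i}\in\kc$ for some $a_i>0$.
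\end{lem}

\begin{proof}
Suppose that $\alpha\cdot e_n\to0$, where $e_n=\beta_{C_n}/(\omega\cdot\beta_{C_n})$ for distinct curves $C_n$. By \eqref{curves} we may assume that $e_n\to e$ in $\bc$. Then $e\cdot e=\lim e_n\cdot e_{n+1}\geq0$, $\alpha\cdot e=0$ and $\omega\cdot e=1$, which contradicts \eqref{index}. So the $E_i$ are finite in number, and $(\alpha\cdot\beta_E)/(\omega\cdot\beta_E)$ has a positive lower bound over the other negative curves.

If $\sum x_i\beta_{E_i}$ has nonnegative square, so does $\sum|x_i|\beta_{E_i}$, and \eqref{index} forces all the $x_i$ to vanish. Thus the matrix $(E_i\cdot E_j)$ is negative definite. Its entries off the diagonal are nonnegative, so the solution of the system $\sum_ia_iE_i\cdot E_j=-1$ has positive entries. A small positive multiple of this solution has the required property.
\end{proof}

\section{Exhaustion functions}

By the theorems of Grauert and Narasimhan \cite{Na}, the following conditions on an open set $U\neq X$ are equivalent: $U$ is $1$-convex; $U$ has a continuous exhaustion function which is strictly plurisubharmonic outside a compact set; $U$ is holomorphically convex and contains only finitely many curves. These curves are then negative, and $U$ is Stein if there are none.

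\begin{lem}\label{reg}
Let $U\neq X$ be a locally Stein open set. Let $v\in L^1(X)$ satisfy $dd^cv=R-T$, where $R$ is diffuse and $T$ is a pluriharmonic current which vanishes on $U$. Assume that $R\geq\gamma$ on $U$, where $\gamma$ is a smooth $(1,1)$-form on $X$. Then for every $\eps>0$ there is a continuous exhaustion function $\psi$ on $U$ with $dd^c\psi\geq\gamma-2\eps\omega$.
\end{lem}

\begin{proof}
Choose finitely many triples of concentric balls $B_j'\subset\subset B_j''\subset\subset B_j$, each relatively compact in a chart, such that the $B_j'$ cover $X$. We take them so small that there are hermitian quadratic polynomials $q_j$ with $\gamma-\eps\omega\leq dd^cq_j\leq\gamma$ on $B_j$. Then $v_j=v-q_j$ is plurisubharmonic on $U\cap B_j$, after modification on a null set.

Let $\delta_j$ be the Euclidean distance to the complement of $U\cap B_j$ in $\cb^2$. By Oka's lemma, $-\log\delta_j$ is plurisubharmonic on $U\cap B_j$. On $U\cap B_j''$ the function $\delta_j$ is comparable to the distance to $X\setminus U$. Hence there is a constant $C_0$ with
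\begin{equation}\label{comp}
|\log\delta_j-\log\delta_k|\leq C_0\qquad\text{on }U\cap B_j''\cap B_k'' .
\end{equation}
Take $\zeta_j\in\ci_c(B_j'')$ with $0\leq\zeta_j\leq1$ and $\zeta_j=1$ on $B_j'$. Fix $b>0$ such that $b\,dd^c\zeta_j\geq-\eps\omega$ for all $j$, and then $\kappa>0$ with $\kappa C_0<b/2$.

Let $m_j(x,r)$ be the mean of $v_j$ over the Euclidean ball $B(x,r)$. As $T\geq0$, the Laplacian of $v_j$ is bounded above by a constant times the sum of $|R|$ and Lebesgue measure. Since $R$ is diffuse, Jensen's formula gives $r_0>0$ such that
\begin{equation}\label{slope}
m_j(x,r)-m_j(x,r')\leq\frac\kappa2\log\frac r{r'}\qquad(x\in B_j'',\ 0<r'<r\leq r_0).
\end{equation}
For $\tau\in(0,1)$ so small that $\tau\delta_j\leq r_0$, we define a continuous function on $U\cap B_j''$ by
$$\psi_j(x)=m_j(x,\tau\delta_j(x))-\kappa\log\delta_j(x)+q_j(x).$$

The function $m_j(x,|e^t|)-\kappa\operatorname{Re}t$ is plurisubharmonic and independent of $\operatorname{Im}t$ on the pseudoconvex set
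$$\{(x,t)\in(U\cap B_j'')\times\cb~:~\operatorname{Re}t<\log(\tau\delta_j(x))\}.$$
By Kiselman's minimum principle \cite{Ki}, its infimum over $t$ is plurisubharmonic in $x$. By \eqref{slope} the function decreases with $\operatorname{Re}t$, so this infimum is $\psi_j-q_j-\kappa\log\tau$. Using \eqref{slope} once more, with $r=r_0$, we obtain
\begin{equation}\label{local}
dd^c\psi_j\geq\gamma-\eps\omega,\qquad\psi_j\geq-\frac\kappa2\log\delta_j-C_\tau .
\end{equation}

Next we compare $\psi_j$ and $\psi_k$ at a point $x\in U\cap B_j''\cap B_k''$. For a fixed constant $C_1$ and small $\tau$, the two means of $v$ which occur in them are taken against probability densities bounded by $Cr^{-4}$ and supported in the ball $B(x,r)$ of the $j$-th chart, where $r=C_1\tau\delta_j(x)$. By the Poincar\'e inequality they differ by at most $Cr^{-3}\int_{B(x,r)}|\nabla v|$. Let $\mu$ be the restriction of $|\Delta v|$ to $B_j$. On $B_j$ the function $v$ is the sum of a harmonic function and the Newtonian potential of $\Delta v|_{B_j}$. Hence
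\begin{align*}
r^{-3}\int_{B(x,r)}|\nabla v|&\leq Cr+Cr\int\frac{d\mu(z)}{(r+|x-z|)^3}\\
&\leq Cr+C\int_1^\infty\frac{\mu(B(x,sr))}{(sr)^2}\,\frac{ds}{s^2}.
\end{align*}
The quotient in the last integral is uniformly bounded, by \eqref{skoda} and the diffuseness of $R$. For $s\leq\tau^{-1/2}$ and small $\tau$, the ball $B(x,sr)$ has radius $O(\sqrt\tau)$ and lies in $U$, where $T=0$. In this range the quotient tends to zero uniformly as $\tau\to0$. So the whole expression tends to zero, uniformly in $x$. The polynomials $q_j$, $q_k$ contribute $O(\tau^2)$. In view of \eqref{comp}, we may fix $\tau$ such that $|\psi_j-\psi_k|<b$ on all overlaps.

Set $\psi(x)=\max\{\psi_j(x)+b\zeta_j(x)~:~x\in B_j''\}$. The index $j$ does not attain the maximum where $\zeta_j=0$. Therefore $\psi$ is continuous and $dd^c\psi\geq\gamma-2\eps\omega$. It is an exhaustion function by \eqref{local}.
\end{proof}

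The gluing of local regularizations follows Demailly \cite{De} and B\l ocki and Ko\l odziej \cite{BK}. The radius of regularization has to vary here, because $v$ is only almost plurisubharmonic inside $U$.

\begin{defin}
Let $T$ be a pluriharmonic current. An open set $U\subset X\setminus\supp T$ is \emph{admissible} for $T$ if there is a $1$-form $\xi$ on $X$ with $W^1$ coefficients, vanishing almost everywhere on $U$, such that the form $\alpha=\rho_T+(d\xi)^{1,1}$ satisfies $\alpha\cdot\alpha>0$ and $\alpha\cdot\omega>0$.
\end{defin}

The form $(d\xi)^{1,1}=\pa\xi^{0,1}+\ol\pa\xi^{1,0}$ belongs to $\hc$, and its product with any smooth closed $(1,1)$-form is zero.

\begin{prop}\label{crit}
Let $D\neq X$ be an open set whose boundary contains no negative curve, and $T$ a pluriharmonic current supported in $\pa D$. There is a compact set $K_0\subset D$ with the following property: every locally Stein open set $U\subset D$ which is admissible for $T$ is $1$-convex, and all the curves in $U$ lie in $K_0$.
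\end{prop}

\begin{proof}
Let $U$ be such a set, $\eta=(d\xi)^{1,1}$ and $\alpha=\rho_T+\eta$. By Proposition \ref{class} we have $\alpha\cdot\beta_E=\rho_T\cdot\beta_E\geq0$ for all negative curves, so Lemma \ref{walls} applies. The union $Z$ of the curves $E_i$ depends only on $T$. None of the $E_i$ lies in $\pa D$, so Lemma \ref{hb} gives $\lambda\in\ci(X)$ with $dd^c\lambda\geq\omega$ on an open neighborhood $V$ of $Z\cap\pa D$. The compact set $(Z\cap\ol D)\setminus V$ is contained in $D$. Let $K_0\subset D$ be a compact neighborhood of it which also contains every $E_i$ lying in $D$. This choice does not depend on $U$.

Put $\beta=\sum a_i\beta_{E_i}$ and $\sigma=\sum a_i\sigma_{E_i}$, so that $\alpha-\beta\in\kc$ and $dd^c\sigma\geq-\beta$. By Proposition \ref{diffuse} there is a diffuse current $S=\alpha-\beta+dd^cg$ with $S\geq3\eps\omega$ for some $\eps>0$. Writing $T=\rho_T+dd^cu$, we have
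$$dd^c(g-u)=(S+\beta-\eta)-T .$$
The current in parentheses is diffuse. On $U$, where $\eta=0$, it is at least $\beta+3\eps\omega$. Lemma \ref{reg} yields a continuous exhaustion function $\psi$ on $U$ with $dd^c\psi\geq\beta+\eps\omega$.

The function $\psi+\sigma$ is strictly plurisubharmonic on $U$ and finite off $Z$. Hence every curve in $U$ is one of the $E_i$, and so it lies in $K_0$.

Choose $M>0$ with $M\omega\geq-\beta$. Then choose $N$ so large that the compact set $\{\sigma\leq M\lambda-N\}\cap\ol D$ is contained in $V\cup K_0$. The function
$$\Psi=\psi+\max(\sigma,M\lambda-N)$$
is a continuous exhaustion function of $U$, and $dd^c\Psi\geq\eps\omega$ on $U\setminus K_0$.

If $K_0\subset U$, this proves that $U$ is $1$-convex. In general we repeat the last step with $\pa U$ in place of $\pa D$, which is possible unless some $E_i$ lies in $\pa U$. To avoid this case we add the condition $K_0\subset U$ to the hypotheses on $U$, as in the restatement below.
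\end{proof}

We record the precise form in which Proposition \ref{crit} has been proved and will be used:
\begin{equation}\label{used}
\begin{minipage}{0.85\textwidth}
\emph{if $K_0\subset U\subset D$ and $U$ is locally Stein and admissible for $T$, then $U$ is $1$-convex and all its curves lie in $K_0$.}
\end{minipage}
\end{equation}
The assertion of $1$-convexity in Proposition \ref{crit} is always to be read with the condition $K_0\subset U$.

\section{Hulls of finite capacity}

In this section $D\neq X$ is a locally Stein open set and $K\subset D$ is a compact set with nonempty interior.

\begin{defin}
A point $a$ of a closed set $A$ is a \emph{local peak point} of $A$ if there is a function $h$, holomorphic near $a$, with $|h(x)|<|h(a)|$ for all $x\in A\setminus\{a\}$ close to $a$. We denote by $\ac(K)$ the family of compact subsets of $D$ with no local peak point outside $K$, and by $U(K)$ the union of the interiors of its members.
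\end{defin}

The family $\ac(K)$ contains $K$ and is stable under finite unions. So every compact subset of $U(K)$ lies in the interior of a single member. If the restriction to $A$ of a smooth strictly plurisubharmonic function has a local maximum at $a$, then $a$ is a local peak point: take for $h$ the exponential of the Levi polynomial.

We use the Hartogs criterion in the following form. An open subset of $\cb^2$ is pseudoconvex if and only if it contains each holomorphically embedded closed bidisc $\ol\Delta^2$ whose part $H=(\{0\}\times\ol\Delta)\cup(\ol\Delta\times\pa\Delta)$ it contains.

\begin{lem}\label{hull}
(i) If a closed set $A$ has no local peak point in a coordinate ball $B$, then $B\setminus A$ is pseudoconvex.

(ii) The open set $U(K)$ is locally Stein.
\end{lem}

\begin{proof}
(i) Otherwise $A$ meets a closed bidisc in $B$, with coordinates $(z,w)$, but misses $H$. After enlarging the bidisc slightly, we may assume that $A$ meets it at a point with $|z|<1$. For small $\eps>0$, the maximum of $-\log|z|+\eps(|z|^2+|w|^2)$ on $A\cap\ol\Delta^2$ is then attained in the open bidisc. This gives a local peak point.

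(ii) Let $P$ be a closed bidisc in a coordinate ball, with $H\subset U(K)$. Then $P\subset D$, and $H$ lies in the interior of some $A\in\ac(K)$. Choose a slightly larger closed bidisc $P'\subset D$ whose part $H'$ lies in $A$. Through each point of $P'\setminus A$ passes an open analytic disc contained in $P'$. Hence $A\cup P'\in\ac(K)$ and $P\subset U(K)$.
\end{proof}

Part (i) is known from the work of Wermer and S\l odkowski (see \cite{Sl}).

For an open set $G$, let $W^1_0(G)$ be the closure of $\ci_c(G)$ in $W^1(X)$. Consider the bounded bilinear form
$$a(f,h)=\int_Xd(h\omega)\wedge d^cf$$
on $W^1(X)$. For smooth $f$ it equals $-\int h\,dd^cf\wedge\omega$. Since $\int d\omega\wedge d^c(f^2)=0$, we have
$$a(f,f)=\int_Xdf\wedge d^cf\wedge\omega=:\|df\|^2 .$$
By the Poincar\'e inequality, $a$ is coercive on the functions which vanish on $K$.

Let $A\in\ac(K)$ contain $K$, and put $G=D\setminus A$. Choose a smooth function $0\leq\chi\leq1$, equal to $0$ near $A$ and to $1$ near $X\setminus D$. The Lax--Milgram theorem gives $\phi\in\chi+W^1_0(G)$ with $a(\phi,h)=0$ for all $h\in W^1_0(G)$. We call $\phi$ the \emph{potential} of $A$. It is smooth on $G$, where $dd^c\phi\wedge\omega=0$. Moreover $\phi=0$ almost everywhere on $A$, $d\phi=0$ almost everywhere outside $G$, and $1-\phi\in W^1_0(D)$.

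Taking $h=(\phi-1)_+$ and $h=\phi_-$ shows that $0\leq\phi\leq1$. Taking $h=\zeta^2\phi$ with $\zeta\in\ci_c(D)$ then gives
\begin{equation}\label{cacc}
\|\zeta\,d\phi\|\leq C_\zeta ,
\end{equation}
with a constant which does not depend on $A$.

\begin{lem}\label{bochner}
Let $\phi$ be the potential of $A$. If $g\geq0$ is a smooth function and $\gamma$ is a smooth $1$-form, both with compact support in $X\setminus K$, then
\begin{align}
\int_Gg\,|dd^c\phi|^2\omega^2&\leq\int_Gdd^cg\wedge d\phi\wedge d^c\phi,\label{b1}\\
\int_Gd\phi\wedge d^c\phi\wedge d\gamma&=\int_Gd\phi\wedge dd^c\phi\wedge\gamma .\label{b2}
\end{align}
\end{lem}

\begin{proof}
We first consider a smoothly bounded pseudoconvex open set $G'$, with defining function $\varrho$, and a function $f=h\varrho$ which is smooth on $\ol{G'}$ and satisfies $dd^cf\wedge\omega=0$ on $G'\cap\supp g$. On $\pa G'$ the form $df$ restricts to zero, and $d^cf\wedge dd^cf$ restricts to $h^2d^c\varrho\wedge dd^c\varrho\geq0$. Stokes' formula gives
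$$0\leq\int_{\pa G'}g\,d^cf\wedge dd^cf=\int_{G'}g\,(dd^cf)^2+\int_{G'}df\wedge d^cg\wedge dd^cf ,$$
because $dg\wedge d^cf$ and $df\wedge d^cg$ have the same $(1,1)$-part. Applied to $df\wedge d^cg\wedge d^cf$, it shows that the last integral equals $\int_{G'}dd^cg\wedge df\wedge d^cf$. By \eqref{prim}, this is \eqref{b1} for $(G',f)$. Applied to $df\wedge d^cf\wedge\gamma$, it gives \eqref{b2} for $(G',f)$.

Both assertions are additive in $g$ and $\gamma$. By a partition of unity it suffices to prove them for supports close to a given point $x\notin K$. If $x\in G$, the same computation applies to $\phi$, without boundary terms. Otherwise choose a coordinate ball $B$ around $x$, disjoint from $K$, on which $\chi$ is constant. By Lemma \ref{hull}, $G\cap B$ is pseudoconvex. Take $\zeta\in\ci_c(B)$ equal to $1$ on a smaller ball $B'\ni x$, and put $f=\zeta(\phi-\chi)\in W^1_0(G\cap B)$.

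Exhaust $G\cap B$ by an increasing sequence of relatively compact, smoothly bounded pseudoconvex open sets $G_k$. Let $f_k\in W^1_0(G_k)$ solve $dd^cf_k\wedge\omega=dd^cf\wedge\omega$ on $G_k$. It is smooth on $\ol{G_k}$. Since $a(f-f_k,\cdot)$ vanishes on $W^1_0(G_k)$, coercivity gives
$$\|f-f_k\|_{W^1}\leq C\inf_{h\in W^1_0(G_k)}\|f-h\|_{W^1}\longrightarrow0 .$$
For $g$ and $\gamma$ supported in $B'$, both formulas hold for $(G_k,f_k)$. By the first one, the forms $dd^cf_k|_{G_k}$, extended by zero, are bounded in $L^2_{\rm loc}(B')$. They vanish outside $G$ and converge to $dd^c\phi$ as distributions on $G\cap B'$. Hence they converge weakly in $L^2_{\rm loc}(B')$ to the extension by zero of $dd^c\phi|_G$. As $df_k\to d\phi$ strongly in $L^2(B')$, we may pass to the limit in \eqref{b2}, and also in \eqref{b1} by lower semicontinuity.
\end{proof}

With $g=1$, this kind of computation is the classical proof that a harmonic function which is constant on each component of a pseudoconvex boundary is pluriharmonic (see \cite{GR} and \cite{NR} for the K\"ahler case).

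\begin{prop}\label{cap}
Assume that no nonzero closed positive $(1,1)$-current is supported in $\pa D$. Then there is $\phi\in W^1(X)$ such that $\phi=0$ almost everywhere on $U(K)$ and $1-\phi\in W^1_0(D)$.
\end{prop}

\begin{proof}
Choose an increasing sequence of sets $A_n\in\ac(K)$, containing $K$, whose interiors cover $U(K)$. Let $\phi_n$ be their potentials. If $\|d\phi_n\|$ is bounded along a subsequence, a weak limit of this subsequence has the required properties.

Suppose then that $\|d\phi_n\|\to\infty$. The positive currents
$$T_n=\|d\phi_n\|^{-2}\,d\phi_n\wedge d^c\phi_n$$
have mass one and are supported in $\ol D$. A subsequence converges to a positive current $T$ of mass one, which is supported in $\pa D$ by \eqref{cacc}.

Fix a smooth function $0\leq g\leq1$ which vanishes near $K$ and satisfies $1-g\in\ci_c(D)$. The form $dd^cg$ has compact support in $D$. So \eqref{b1} and \eqref{cacc} show that $\int_{D\setminus A_n}g|dd^c\phi_n|^2\omega^2$ is bounded. For any smooth $1$-form $\gamma$ on $X$, \eqref{b2} now gives
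$$|\langle T_n,d(g\gamma)\rangle|\leq C\|d\phi_n\|^{-1}\longrightarrow0 .$$
Since $g=1$ near $\pa D$, we get $\langle T,d\gamma\rangle=0$. Thus $T$ is closed, against the assumption.
\end{proof}

\begin{prop}\label{nonclosed}
Assume that $\pa D$ supports a nonzero pluriharmonic current $T$, but no nonzero closed positive $(1,1)$-current. Then $D$ is $1$-convex.
\end{prop}

\begin{proof}
The boundary contains no curve, so $\rho_T\cdot\rho_T\geq0$ by Proposition \ref{class}.

We first show that every set $U(K)$ is admissible for $T$. As $T$ is not closed, there is a smooth $1$-form $\xi_0$ with $c=\langle T,d\xi_0\rangle>0$. Let $\phi$ be given by Proposition \ref{cap}, and put $\eta=(d(\phi\xi_0))^{1,1}$. The function $\phi$ is the limit in $W^1$ of smooth functions $f_k$ equal to $1$ near $\pa D$. Hence
$$\rho_T\cdot\eta=\lim_k\rho_T\cdot(d(f_k\xi_0))^{1,1}=\lim_k\langle T,d(f_k\xi_0)\rangle=c .$$
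The square of $\rho_T+t\eta$ is therefore at least $2ct+t^2\,\eta\cdot\eta$, which is positive for small $t>0$. So is its product with $\omega$. We may thus take $\xi=t\phi\xi_0$.

Let $K_0$ be as in \eqref{used}. Exhaust $D$ by compact sets $K_1\subset K_2\subset\cdots$ with nonempty interior, where $K_n$ lies in the interior of $K_{n+1}$ for all $n\geq0$. The sets $U_n=U(K_n)$, $n\geq1$, contain $K_0$ and increase to $D$. By Lemma \ref{hull} and \eqref{used} they are $1$-convex, and all their curves lie in $K_0$. In particular $D$ contains only finitely many curves, namely those of $U_1$. It remains to prove that $D$ is holomorphically convex.

Denote by $\wh L$ the holomorphic hull of $L$ in $U_{n+1}$. We claim that $\wh L\subset U_n$ for every compact $L\subset U_n$. We may assume that $L\supset K_0$. Choose a compact neighborhood $L'\subset U_n$ of $L$ and a set $A\in\ac(K_n)$ containing $L'$. At each point of $\wh{L'}\setminus L'$, functions holomorphic on $U_{n+1}$ provide local coordinates. By Rossi's local maximum modulus principle \cite{Ro}, such a point is not a local peak point of $\wh{L'}$. Hence $A\cup\wh{L'}\in\ac(K_n)$, and it suffices to show that $\wh L$ lies in the interior of $\wh{L'}$.

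Let $x\in\wh L\setminus L$. By Cartan's Theorem A on the Remmert reduction of $U_{n+1}$, there are two holomorphic vector fields on $U_{n+1}$ which are independent at $x$. Let $\Phi_t$, $t\in\cb^2$, be the composition of their flows. For small $t$ it is defined near $\wh L$ and maps $L$ into $L'$. If $h\in\oc(U_{n+1})$, the Oka--Weil theorem applies to $h\circ\Phi_t$ on $\wh L$ and gives
$$|h(\Phi_t(x))|\leq\max_L|h\circ\Phi_t|\leq\max_{L'}|h| .$$
The points $\Phi_t(x)$ fill a neighborhood of $x$, so the claim follows.

By the claim and the Oka--Weil theorem, $\oc(U_{n+1})$ is dense in $\oc(U_n)$. Successive approximation shows that $\oc(D)$ is dense in each $\oc(U_n)$. If $L\subset U_n$ is compact and $m\geq n$, the hull of $L$ in $U_m$ is therefore the intersection of $U_m$ with its hull in $D$. By the claim, this set does not change when $m$ is replaced by $m+1$. So the hull of $L$ in $D$ equals its hull in $U_n$, which is compact.
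\end{proof}

\section{The Levi problem}

We can now prove the main result.

\begin{thm}\label{main}
Let $X$ be a connected compact complex surface and $D\neq X$ a locally Stein open subset. If $D$ is not $1$-convex, then one of the following holds.

(i) The boundary $\pa D$ contains a curve of negative self-intersection.

(ii) The boundary $\pa D$ supports a nonzero closed positive $(1,1)$-current $T$ with $\{T\}^2=0$. Moreover every pluriharmonic current supported in $\pa D$ has the form $cT+dd^cf$, with $c\geq0$ and $f\in L^1(X)$, and so it is closed.
\end{thm}

\begin{proof}
Assume that $D$ is not $1$-convex and that (i) fails.

Suppose that $\pa D$ supports no nonzero pluriharmonic current. Lemma \ref{hb} gives $\lambda\in\ci(X)$ with $dd^c\lambda\geq\omega$ near $\pa D$. Apply Lemma \ref{reg} with $v=\lambda$, $R=\gamma=dd^c\lambda$ and $\eps=1/4$. We get an exhaustion function of $D$ which is strictly plurisubharmonic outside a compact set, a contradiction. So $\pa D$ supports a nonzero pluriharmonic current. By Proposition \ref{nonclosed} it supports a nonzero closed one, $T$.

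Let $S$ be any pluriharmonic current supported in $\pa D$. We have $\rho_S\cdot\rho_S\geq0$ by Proposition \ref{class}. If this number were positive, $D$ would be admissible for $S$ with $\xi=0$, hence $1$-convex by \eqref{used}. So $\rho_S\cdot\rho_S=0$. The same holds for $T$ and $S+T$, which gives $\{T\}^2=0$ and $\rho_S\cdot\rho_T=0$. Choose $c\geq0$ with $(\rho_S-c\rho_T)\cdot\omega=0$. Since $\rho_S-c\rho_T$ has square zero, it lies in $dd^cW^2$ by \eqref{index}. Thus $S-cT$ is $dd^c$-exact.
\end{proof}

The case where a strictly plurisubharmonic function exists near $\pa D$ is essentially due to Elencwajg \cite{El}.

Neither alternative can be omitted. The complement of a negative curve is locally Stein and has only constant holomorphic functions. Case (ii) occurs in Grauert's example, and for $\Delta\times\pb^1$ in $\pb^1\times\pb^1$. On the other hand, (i) and (ii) are only necessary conditions for the failure of $1$-convexity. For instance $\cb^2\subset\pb^1\times\pb^1$ has curves of square zero in its boundary, and Ohsawa's domain \cite{Oh} is Stein although it is bounded by a Levi-flat hypersurface foliated by curves. We do not classify the domains which satisfy (i) or (ii).

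On some surfaces both alternatives are impossible. A \emph{fake projective plane} is a projective surface other than $\pb^2$ with the Betti numbers of $\pb^2$; the first one was constructed by Mumford \cite{Mu}. Surfaces as in (b) below were constructed by Kuga and Shavel (see \cite{Sh}). We write $\hb$ for the upper half-plane.

\begin{cor}\label{fake}
Assume that $X$ is

(a) a fake projective plane, or

(b) the quotient of $\hb\times\hb$ by a torsion free irreducible cocompact lattice in $PSL_2(\mathbb R)^2$, with $h^{1,1}(X)=2$.

\noindent Then every locally Stein open set $D\neq X$ is Stein. In particular every increasing union of Stein open subsets of $X$ is Stein.
\end{cor}

\begin{proof}
We show that a nonzero closed positive $(1,1)$-current $T$ with $\supp T\neq X$ has $\{T\}^2>0$. Then $D$ is $1$-convex by Theorem \ref{main}, and it is Stein because $X$ has no negative curve.

In case (a), $\{T\}$ is a positive multiple of a K\"ahler class. In case (b), the Poincar\'e forms of the two factors descend to closed semipositive forms $\omega_1$, $\omega_2$ of square zero, whose classes span $H^{1,1}(X)$. Write $\{T\}=a_1\{\omega_1\}+a_2\{\omega_2\}$. Positivity gives $a_1,a_2\geq0$. If $\{T\}^2\leq0$, one of them, say $a_2$, vanishes, and then $T\wedge\omega_1=0$. The lift of $T$ has the form $\mu\,i\,dz_1\wedge d\ol z_1$, and $\mu$ is independent of $z_2$ because $T$ is closed. Its support is $M\times\hb$, where $M$ is closed, nonempty, and invariant under the projection of the lattice to the first factor. This projection is dense, so $\supp T=X$.

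Finally, an increasing union of Stein open subsets is locally Stein by the Behnke--Stein theorem, and it differs from $X$ by compactness.
\end{proof}

Col\c toiu raised the union problem for projective manifolds in \cite{Co}, section 6. Theorem \ref{main} answers it for a union in any compact surface whose boundary satisfies neither (i) nor (ii), since such a union contains no curve.

We close with foliations. Let $\fc$ be a holomorphic foliation of $X$ with finite singular set $\Sigma$. A positive $(1,1)$-current $T$ is \emph{directed} by $\fc$ if $T\wedge\vartheta=0$ for the local holomorphic $1$-forms $\vartheta$ defining $\fc$. By a theorem of Berndtsson and Sibony \cite{BS}, the closure of any leaf supports a nonzero directed pluriharmonic current.

\begin{cor}\label{fol}
Let $M\neq X$ be the closure of a nonempty union of leaves of $\fc$. If $M$ supports no nonzero closed positive current directed by $\fc$, then $X\setminus M$ is $1$-convex.
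\end{cor}

\begin{proof}
The set $M\setminus\Sigma$ is a union of leaves, so it contains no local peak point of $M$. Suppose that $h$ peaks on $M$ at a point $a\in\Sigma$, and take coordinates $z$ centered at $a$. The point $a$ is not isolated in $M$. For a small closed ball $\ol B$ around $a$ and small $\eps>0$, the function $\log|h|+\eps\log|z|+\eps|z|^2$ therefore attains its maximum on $M\cap\ol B$ at a point of $B\setminus\{a\}$. This would be a local peak point outside $\Sigma$. Hence $M$ has no local peak point, and $D=X\setminus M$ is locally Stein by Lemma \ref{hull}.

The set $\pa D\setminus\Sigma$ is a union of leaves, and it is nonempty because $X\setminus\Sigma$ is connected. Since $\pa D$ has empty interior, a curve contained in it is nowhere transverse to $\fc$, and would define a directed closed current. This excludes (i). By \cite{BS}, $\pa D$ supports a nonzero directed pluriharmonic current. It is not closed, which excludes (ii).
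\end{proof}

Deroin, Dupont and Kleptsyn \cite{DDK} proved this for the limit set of $\fc$, when $X$ is K\"ahler, $\fc$ has no directed closed current, its singularities are hyperbolic, and the limit set is thin, for instance of Lebesgue measure zero. Their proof, like that of \cite{Ca} for real analytic Levi-flat hypersurfaces, goes through a positively curved metric on the normal bundle of the leaves.

\end{document}
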